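# The Caffarelli–Gutiérrez theorem for the complex Monge–Ampère equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Harnack inequality and the Hölder estimate for the linearized complex Monge–Ampère equation when the determinant is only bounded between two positive constants. The estimates hold on compact Kähler manifolds and in the interior of convex or strictly pseudoconvex domains. Under the same hypothesis the potential lies in $W^{2,1+\varepsilon}$, and in $C^{1,\varepsilon}$ in complex dimension two. We also obtain a complex Pogorelov estimate with no convexity assumption. The sections of a convex function are replaced by geodesic balls of a family of twisted Kähler–Einstein metrics.

## 1. Introduction

Let $\phi$ be convex, with $\lambda\le\det D^2\phi\le\Lambda$, and vanish on the boundary of a convex domain. Caffarelli and Gutiérrez [CG] proved interior Harnack and Hölder estimates for the linearized operator. Moreover, $\phi$ is locally in $C^{1,\varepsilon}$ [C] and in $W^{2,1+\varepsilon}$ [DFS, Sch]. These theorems rest on the geometry of sections, which comes from convexity and John's lemma. Neither tool is available for plurisubharmonic (psh) functions.

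### Previous results

To our knowledge, the best results in the complex case are the following.

* **The linearized equation.** Xu [X] proved Harnack and Hölder estimates when the determinant is close to $1$ and $\phi$ is uniformly close to a smooth strictly psh function. The proof uses the perturbative $W^{2,p}$ theory of Cheng–Xu [CX]. Wang–Zhou [WZ] allow arbitrary $\lambda,\Lambda$, but their Harnack inequality assumes extra integrability of the coefficients. On compact manifolds, Guo–Phong–Sturm [GPS] proved integral bounds for the Green function, which give $L^\infty$ estimates.
* **The potential.** For bounded densities on compact Kähler manifolds, every Hölder exponent below $2/n$ is known [H]. For positive Hölder continuous densities, $C^{2,\alpha}$ estimates were proved in [LWZ, HZ].
* **Interior second derivative estimates.** These are known on convex domains [Bl], under a convexity-type condition on the solution [CHS], under a quadratic lower bound on a sufficiently large ball [HS] (see also [CL]), and under a suitable $C^{1,\alpha}$ bound [DH].

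### New results

Throughout, $n\ge2$. Let $\Omega\subset\mathbb C^n$ be open with diameter at most $D$. Let $\phi\in C^2(\Omega)\cap C(\overline\Omega)$ be psh, with
$$0<\lambda\le f:=\det(\phi_{i\bar j})\le\Lambda\ \text{ in }\Omega,\qquad \phi=0\ \text{ on }\partial\Omega. \tag{1.1}$$
Put $L_\phi u=f\phi^{i\bar j}u_{i\bar j}$ and $\Omega_\sigma=\{\phi<-\sigma\}$. By comparison, $\lambda^{1/n}\operatorname{dist}(\cdot,\partial\Omega)^2\le-\phi\le\Lambda^{1/n}D^2$.

**Theorem A.** *Given the data $n,\lambda,\Lambda,D$, $H\ge1$, $\beta\in(0,1]$ and $\sigma>0$, there is $\gamma>0$ with the following property. Assume (1.1) and*
$$|\phi|\le H\operatorname{dist}(\cdot,\partial\Omega)^\beta+\gamma. \tag{1.2}$$
*Then, for every $p>n$ and $u\in C^2(\Omega)$:*

(a) $\|u\|_{C^\alpha(\Omega_\sigma)}\le C(\|u\|_{L^\infty(\Omega)}+\|L_\phi u\|_{L^p(\Omega)})$.

(b) *If $u\ge0$ and $E\subset\Omega_\sigma$ is connected, then* $\sup_Eu\le C(\inf_Eu+\|L_\phi u\|_{L^p(\Omega)})$.

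(c) $\sup_{\Omega_\sigma}u\le C(\|u_+\|_{L^1(\Omega)}+\|(L_\phi u)_-\|_{L^p(\Omega)})$.

(d) $\|\phi\|_{W^{2,1+\varepsilon}(\Omega_\sigma)}+\|\phi\|_{C^{2/n+\varepsilon}(\Omega_\sigma)}\le C$.

*Here $\varepsilon>0$ depends only on $n$ and $\Lambda/\lambda$, and $\alpha>0$ depends only on these and $p$. The constant $C$ depends on the data and $p$. For $n=2$, $C^{2/n+\varepsilon}$ means $C^{1,\varepsilon}$.*

Condition (1.2) follows from (1.1), by comparison with a barrier, in each of the following cases.

* **$\Omega$ is convex.** If $0\in\partial\Omega$ and $\Omega\subset\{\operatorname{Re}z_1>0\}$, use a multiple of $(\operatorname{Re}z_1)^{1/n}(|z_2|^2+\dots+|z_n|^2-3D^2)$.
* **$\Omega$ is smooth and strictly pseudoconvex.** Use a multiple of a strictly psh defining function.
* **$B_{1-\gamma'}\subset\Omega\subset B_{1+\gamma'}$ with $\gamma'$ small.** Use $\Lambda^{1/n}(|z|^2-(1+\gamma')^2)$. This is the setting of [X], now with arbitrary $\lambda,\Lambda$.

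It also holds on any $\Omega$ if $\phi$ is uniformly close to a function of bounded Hölder norm. Section 7 shows that (1.2) cannot be dropped, even when $f\equiv1$.

**Theorem B.** *Let $(X,\omega_X)$ be a compact connected Kähler manifold. Let $\omega=\omega_X+i\partial\bar\partial\varphi$ be a smooth Kähler metric with $\sup\varphi=0$ and $\lambda\le\omega^n/\omega_X^n\le\Lambda$. Then, for $p>n$ and $u\in C^\infty(X)$,*
$$\|u-\sup u\|_{C^\alpha(X)}\le C\|\Delta_\omega u\|_{L^p(X)},\qquad \|\varphi\|_{W^{2,1+\varepsilon}(X)}+\|\varphi\|_{C^{2/n+\varepsilon}(X)}\le C.$$
*The norms refer to $\omega_X$, and $\alpha,\varepsilon,C>0$ depend only on $X,\omega_X,\lambda,\Lambda,p$.*

In both settings we also prove a scale-invariant Harnack inequality on sections (Theorem 6.1).

**Corollary C (Pogorelov estimate).**

(i) *In Theorem A, with $\gamma$ decreased if necessary, suppose that $\phi\in C^4(\Omega)$. Then*
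$$\sup_{\Omega_\sigma}\Delta\phi\le C\big(1+\|(\Delta\log f)_-\|_{L^p(\Omega)}\big).$$

(ii) *Let $\phi\in C^\beta(\overline\Omega)$ be a Bedford–Taylor solution of (1.1) on any bounded open set. Then $\phi\in W^{2,1+\varepsilon}_{\rm loc}\cap C^{2/n+\varepsilon}_{\rm loc}$. If $f$ is smooth in $\Omega$, so is $\phi$.*

### Method

For each $t>0$ we replace $\omega=i\partial\bar\partial\phi$ by the complete metric $\theta_t$ solving
$$\theta_t+\operatorname{Ric}\theta_t=\omega/t .$$
This is the continuity equation of La Nave–Tian [LT], and is related to Berman's regularization [Be]. It gives $\operatorname{Ric}\theta_t\ge-\theta_t$. The determinant bounds make $\theta_t$ and $\omega/t$ differ by a bounded potential in the interior. Our sections of height $t$ are $\theta_t$-balls of a fixed large radius.

There are three main steps:

1. We construct almost psh peak functions from a lower Ricci bound alone (Proposition 2.3).
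2. We show that the sections shrink as $t$ decreases (Lemma 3.3).
3. We prove a substitute for Caffarelli's strict convexity theorem (Theorem 5.1).

## 2. Kähler metrics with a lower Ricci bound

We write $dd^c=i\partial\bar\partial$, $\omega_E=dd^c|z|^2$, $\Delta_\theta=\operatorname{tr}_\theta dd^c$ and $\operatorname{Ric}\theta=-dd^c\log\theta^n$. The Riemannian metric is normalized so that $\Delta_\theta$ is its Laplacian. In Sections 2 and 3, balls $B(x,r)$, volumes $|E|$ and averages $\langle u\rangle_E$ refer to $\theta$ unless stated otherwise. We often use the arithmetic–geometric mean inequality:
$$\theta'^n=e^h\theta^n\quad\Longrightarrow\quad\operatorname{tr}_\theta\theta'\ge ne^{h/n}\ge n+h. \tag{2.1}$$

A **model** is a complete Kähler metric $\theta$ on a connected manifold $M$ with $\operatorname{Ric}\theta\ge-\theta$ and with bounded geometry in the sense of Cheng–Yau [CY]. The last condition is automatic on compact manifolds and is used only qualitatively. No constant depends on it, and no lower volume bound is assumed. Let $C_b^\infty$ denote the bounded smooth functions with all derivatives bounded.

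We use the following existence theorem of Aubin, Yau and Cheng–Yau ([Y], [CY, §4]).

**(E)** If $\theta$ is complete with bounded geometry and $F\in C_b^\infty$, there is a unique $\psi\in C_b^\infty$ such that $\theta+dd^c\psi$ is uniformly equivalent to $\theta$ and $(\theta+dd^c\psi)^n=e^{\psi-F}\theta^n$. It satisfies $\inf F\le\psi\le\sup F$ and depends continuously on $F$.

We also use standard consequences of the Ricci bound [Bu, ChC, LY, SC]. Here $B=B(x,r)$ with $r\ge1$, and $C=C(n,r)$.

**(R1)** $|B|\le e^{C_nr}|B(x,1)|$ and $|B(x,1)|\le C_n$.

**(R2)** The Poincaré and Sobolev inequalities hold:
$$\langle|u-\langle u\rangle_B|\rangle_B\le C\langle|\nabla u|\rangle_B,\qquad \langle|u|^q\rangle_B^{2/q}\le C\langle|\nabla u|^2+u^2\rangle_{2B},\quad q=\tfrac{2n}{n-1}.$$
By the segment inequality, for any other Kähler metric $\theta'$ there is $z\in B$ with
$$\langle d_{\theta'}(z,\cdot)\rangle_B\le C\langle\operatorname{tr}_\theta\theta'\rangle_{2B}^{1/2}.$$

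**(R3)** Let $U\ge0$.

* If $\Delta U\le U-h$ weakly on $8B$, with $h\ge0$, then $\langle U+h\rangle_B\le C\inf_BU$.
* If $\Delta U=b$ is constant on $2B$, then $\sup_BU\le C(U(x)+|b|)$.
* If $\Delta U\ge-kU$ on $2B$, then $\sup_BU\le C(n,r,k)\langle U\rangle_{2B}$.

Also, $|\nabla u|(x)\le C_n\operatorname{osc}_{B(x,1)}u$ for harmonic $u$.

**(R4)** Let $\nu_x=\int_0^\infty e^{-s}p_s(x,\cdot)\,ds$, where $p_s$ is the heat kernel measure. This is a probability measure, and $u(x)=\int(u-\Delta u)\,d\nu_x$ for $u\in C_b^\infty$. By the Li–Yau upper bound, for each $\tau>0$ there are $r_0\ge1$ and $\delta_0\in(0,\frac14)$, depending only on $n,\tau$, such that
$$|E\cap B(x,r_0)|\le\delta_0|B(x,r_0)|\quad\Longrightarrow\quad\nu_x(E)\le\tau.$$
The same holds under any other lower Ricci bound, with constants depending on that bound.

Our first lemma is a Chern–Levine–Nirenberg inequality.

**Lemma 2.1.** *Let $\theta$ be a model. If $0\le\omega\le K\theta+dd^c\psi$ and $|\psi|\le K$ on $B(x,r+1)$, then*
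$$\int_{B(x,r)}\omega^k\wedge\theta^{n-k}\le C(n,K)|B(x,r+1)|,\qquad 0\le k\le n.$$

*Proof.* We may assume $\omega=K\theta+dd^c\psi$. Let $T=\omega^i\wedge\theta^{n-1-i}$ and let $\zeta$ be a Lipschitz cutoff. Multiply
$$dd^ce^\psi=e^\psi(\omega-K\theta+i\partial\psi\wedge\bar\partial\psi)$$
by $\zeta^2T$ and integrate by parts. Cauchy–Schwarz gives
$$\int\zeta^2\omega\wedge T\le e^{2K}\int(K\zeta^2+|\nabla\zeta|_\theta^2)\,\theta\wedge T.$$
Apply this $k$ times, on balls whose radii differ by $1/n$. ∎

The next lemma combines Yau's integration by parts [Y] with an auxiliary equation, in the spirit of [GPT].

**Lemma 2.2.** *For $L,r\ge1$ there is $\delta=\delta(n,L,r)>0$ with the following property. If $\theta$ is a model and $E\subset\overline B(x,r)$ is compact with $|E|\le\delta|B(x,1)|$, then there is $\Psi\in C_b^\infty$ with*
$$-1\le\Psi\le0,\qquad\theta+dd^c\Psi>0,\qquad(\theta+dd^c\Psi)^n\ge L^n\theta^n\ \text{ on }E.$$

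*Proof.* Let $B=B(x,r+1)$. Choose an open set $E'$ with $E\subset E'\subset B$ and $|E'|\le2\delta|B|$. Choose $h\in C_c^\infty(E')$ with $0\le h\le1+n\log L$ and $h=1+n\log L$ on $E$. By (E), solve
$$\theta'^n=e^{\Psi+h}\theta^n,\qquad\theta'=\theta+dd^c\Psi.$$
Then $-\sup h\le\Psi\le0$, and it suffices to prove $\Psi\ge-1$.

By (2.1), $\Delta_{\theta'}(-\Psi)\ge-\Psi-h$. Since $\theta'$ has bounded curvature, (R4) shows that $\Psi\to0$ at infinity. Thus $v=(-\Psi-k)_+$ has compact support for $k>0$. Integration by parts gives
$$\int v(\theta'^n-\theta^n)=\int i\partial v\wedge\bar\partial v\wedge\sum_i\theta'^i\wedge\theta^{n-1-i}\ge\frac1n\int|\nabla v|^2\theta^n.$$
Also $e^{\Psi+h}-1\le C1_{E'}-cv$, with $C,c>0$ depending on $n,L$. Hence
$$\int(|\nabla v|^2+v^2)\,\theta^n\le C\int_{E'}v\,\theta^n. \tag{2.2}$$

Put $m(k)=|E'\cap\{\Psi<-k\}|/|B|$, so that $m\le2\delta$. The Sobolev and Hölder inequalities give $m(l)\le C(l-k)^{-q}m(k)^{q-1}$ for $l>k>0$. Since $q-1>1$, De Giorgi iteration gives $m(1)=0$ when $\delta$ is small. Then (2.2) with $k=1$ gives $\Psi\ge-1$ everywhere. ∎

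**Proposition 2.3 (peak functions).** *For $\epsilon\in(0,1)$ there is $R(\epsilon)\ge1$, depending only on $n,\epsilon$, such that for every model $(M,\theta)$ and every $x\in M$ there is a smooth function $\eta$ with*
$$dd^c\eta\ge-\epsilon\theta,\qquad\eta\le1,\qquad\eta(x)\ge1-\epsilon,\qquad\eta<0\ \text{ outside }B(x,R(\epsilon)).$$

*Proof.* Put $L=2/\epsilon$ and $d=d(x,\cdot)$, and let $R$ be large. We write $o(1)$ for quantities that tend to zero as $R\to\infty$, uniformly in $(M,\theta,x)$. Choose a smooth $F$ with $-L\le F\le1$ and
$$F=0\text{ on }\{d\le R\},\qquad F\ge0\text{ on }\{d\le6R\},$$
$$F=1\text{ on }\{2R\le d\le6R\},\qquad F=-L\text{ on }\{d\ge7R\}.$$
Solve $\omega^n=e^{\chi-F}\theta^n$ with $\omega=\theta+dd^c\chi$. Then $-L\le\chi\le1$ and $\Delta_\theta\chi\ge\chi-F$. By (R4),
$$\chi\le o(1)\text{ on }\{d\le R/2\},\qquad\chi\le-L+o(1)\text{ on }\{d\ge8R\}. \tag{2.3}$$

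*Step 1: a lower bound in measure.* Fix $r,\tau>0$ and $b\in\{0,1\}$. We claim that if $F\ge b$ on $B(y,R)$, then
$$|\{\chi\le b-\tau\}\cap\overline B(y,r)|\le o(1)|B(y,1)|. \tag{2.4}$$

Let $v=(b-\chi-\tau/2)_+\le L+1$. At points of $B(y,R)$ where $v>0$, (2.1) gives $\operatorname{tr}_\omega\theta\ge ne^{\tau/2n}$. At such points
$$\Delta_\omega v=\operatorname{tr}_\omega\theta-n\ge cv\operatorname{tr}_\omega\theta,\qquad c=c(n,L,\tau)>0.$$
We take high powers, as in proofs of the weak maximum principle [PRS]. For $p\ge3$, the function $V=v^p$ satisfies $\Delta_\omega V\ge cpV\operatorname{tr}_\omega\theta$ on $B(y,R)$.

Put $dm=(\operatorname{tr}_\omega\theta)\,\omega^n$ and $I(s)=\int_{B(y,s)}V^2dm$. Test the last inequality with $\zeta^2V$, and use $|\nabla\zeta|^2_\omega\le|\nabla\zeta|_\theta^2\operatorname{tr}_\omega\theta$. This gives
$$I(s)\le(cp)^{-1}I(s+1)\qquad(s+1\le R).$$
By Lemma 2.1 and (R1), $I(R)\le C(n,L,p)e^{C_nR}|B(y,1)|$. Fix $p$ with $cp\ge e^{C_n+1}$. Then $I(r+1)\le o(1)|B(y,1)|$. Since $dm\ge e^{-L-1}\theta^n$, (2.4) follows.

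*Step 2: a path of models.* For $a\in[0,1]$ solve
$$\vartheta_a^n=e^{\psi_a-a\chi}(2\theta)^n,\qquad\vartheta_a=2\theta+dd^c\psi_a.$$
Then $\psi_0=0$ and $-L\le\psi_a\le1$. Each $\vartheta_a$ is a model, because
$$\operatorname{Ric}\vartheta_a+\vartheta_a=(\operatorname{Ric}\theta+\theta)+(\theta+a\,dd^c\chi)\ge0.$$
By (2.1), $\Delta_{\vartheta_a}\psi_a\le\psi_a-a\chi\le\Delta_{\vartheta_0}\psi_a$. Writing $\nu^a$ for the measures of (R4) for $\vartheta_a$, we get
$$a\int\chi\,d\nu_y^a\le\psi_a(y)\le a\int\chi\,d\nu_y^0. \tag{2.5}$$
Together with (2.3), this gives
$$\int\chi\,d\nu_x^a\le o(1)\ \text{ for all }a\in[0,1],\qquad\psi_1\le-L+o(1)\text{ on }\{d\ge9R\}. \tag{2.6}$$

*Step 3: each $\nu_x^a$ is concentrated on one $\theta$-ball.* Let $\tau=1/(10L+10)$, take $r_0,\delta_0$ from (R4), and put $B_a=B_{\vartheta_a}(x,r_0)$. We have $\theta\le\vartheta_a-dd^c\psi_a$. Apply Lemma 2.1 and the segment inequality to the model $\vartheta_a$. They give a point $y_a$ and a radius $r=r(n,L)$ such that all but a fraction $\delta_0$ of the $\vartheta_a$-volume of $B_a$ lies in $B(y_a,r)$. Thus $\nu_x^a(B(y_a,r))\ge1-\tau$.

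We claim that, for large $R$ and $b\in\{0,1\}$,
$$F\ge b\text{ on }B(y_a,R)\quad\Longrightarrow\quad\int\chi\,d\nu_x^a\ge b-\tfrac12. \tag{2.7}$$
Let $E=\{\chi\le b-\tau\}\cap\overline B(y_a,r)$. By (2.4), Lemma 2.2 applies to $E$ with any prescribed parameter $L'$ once $R$ is large. The function $u=2\Psi-\psi_a$ then satisfies
$$|u|\le L+2,\qquad\Delta_{\vartheta_a}u\ge c(n,L)L'1_E-n.$$
By (R4), $\nu_x^a(E)\le C(n,L)/L'$, which is at most $\tau$ for a suitable $L'$. Therefore $\int\chi\,d\nu_x^a\ge b-\tau-2\tau(L+1)$, proving (2.7).

*Step 4: continuity.* Take $R\ge r$. Let $s(a)$ be the fraction of the $\vartheta_a$-volume of $B_a$ lying in $\{d<4R\}$. It is continuous by (E), since distance spheres have measure zero. Also $s(0)=1$ for large $R$.

If $s(a)=\frac12$, then $B(y_a,r)$ meets both $\{d<4R\}$ and its complement. Hence $F=1$ on $B(y_a,R)$, and (2.7) contradicts (2.6). So $s(1)>\frac12$. Consequently $d(y_1)\le5R$, and $F\ge0$ on $B(y_1,R)$. By (2.5) and (2.7), $\psi_1(x)\ge-\frac12$.

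Now take $\eta=1+(\psi_1-1)/L$ and $R(\epsilon)=9R$. ∎

**Lemma 2.4 (comparison of balls).** *For $K\ge1$ there is an integer $R_1=R_1(n,K)$ with the following property. Let $\theta,\theta'$ be models on $M$, with balls $B,B'$. Suppose that $\theta\le K\theta'+dd^c\psi$ and $|\psi|\le K$ on an open set $O$.*

(a) *If $B(y,R_1)\subset O$ and $d'(y,z)\le1$, then at least $3/4$ of the $\theta'$-volume of $B'(z,1)$ lies in $B(y,R_1)$.*

(b) *If $m\in\mathbb N$ and $B(x,3mR_1)\subset O$, then $B'(x,m)\subset B(x,2mR_1)$.*

*Proof.* Let $\eta$ be a peak function for $\theta$ at $y$, and let $R_1\ge R(\epsilon)+1$. Put
$$U=\min\{1,\,1-\eta+\epsilon(K-\psi)\}$$
on $B(y,R_1)$, and $U=1$ elsewhere. Then $U\ge0$, $U(y)\le(1+2K)\epsilon$, and $\Delta_{\theta'}U\le nK\epsilon$ weakly on $M$. Apply (R3) to $U+nK\epsilon$. It shows that the $\theta'$-average of $U$ on $B'(y,2)$ is at most $C(n,K)\epsilon$. For small $\epsilon$, this and (R1) give (a).

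By (a), $d'(y,z)\le1$ implies $d(y,z)<2R_1$, provided that $B(y,R_1)\cup B(z,R_1)\subset O$. If (b) failed, a $\theta'$-geodesic from $x$ of length less than $m$ would reach $\partial B(x,2mR_1)$. Stop it at the first such point and divide it into $m$ equal pieces to get a contradiction. ∎

## 3. Metrics close to a model

A Kähler form $\omega$ is **$K$-close** to a model $\theta$ on an open set if, on that set,
$$K^{-1}\theta^n\le\omega^n\le K\theta^n,\qquad\omega\le K\theta+dd^c\psi,\qquad\theta\le K\omega+dd^c\psi',$$
for smooth functions with $|\psi|,|\psi'|\le K$. This does not require a pointwise comparison of the metrics.

**Lemma 3.1 (growth lemma).** *There are $R_2\ge1$ and $\delta\in(0,1)$, depending only on $n,K$, with the following property. Let $\omega$ be $K$-close to $\theta$ on $B=B(x,R_2)$. If $v\le1$ and $\Delta_\omega v\ge-\delta$ on $B$, and $|\{v\ge0\}\cap B|\le\delta|B|$, then $v(x)\le\frac12$.*

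*Proof.* Put $\epsilon=1/(8K+4)$ and $R_2=R(\epsilon)+1$, and let $\eta$ be a peak function at $x$. For small $\delta$, Lemma 2.2 applies to $E=\{v\ge0\}\cap\overline B(x,R(\epsilon))$ with $L=3K^2$. Set
$$W=v+\eta+\epsilon\Psi+2\epsilon\psi'.$$
If also $\delta<\epsilon$, then on $E$
$$\Delta_\omega W\ge-\delta+\epsilon\operatorname{tr}_\omega(\theta+dd^c\Psi)-2nK\epsilon\ge nK\epsilon-\delta>0.$$
So the maximum of $W$ on $\overline B(x,R(\epsilon))$ is attained where $v<0$ or where $\eta<0$. It is therefore at most $1+2K\epsilon$. Evaluating at $x$ gives $v(x)\le(4K+2)\epsilon=\frac12$. ∎

**Lemma 3.2 (weak Harnack inequality).** *For $r\ge1$ and $\mu>0$ there is $c=c(n,K,r,\mu)\in(0,1)$ with the following property. Suppose that on $B(x,r+R_2+2)$ the form $\omega$ is $K$-close to $\theta$, $u\ge0$, and $\Delta_\omega u\le c$. If $|\{u\ge1\}\cap B(x,r)|\ge\mu|B(x,r)|$, then $u\ge c$ on $B(x,r)$.*

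*Proof.* Let $s=e^{-l}$ with $l\ge2$ to be chosen, and require $c\le s\delta$. The function $U=-\log(u+s)$ satisfies
$$U\le l,\qquad\Delta_\omega U\ge|\nabla U|_\omega^2-\delta.$$
Put $B=B(x,r+R_2)$. Test with $\zeta^2$, where $\zeta=(1-d(\cdot,B))_+$. Lemma 2.1 gives
$$\int_B|\nabla U|_\omega^2\,\omega^n\le\int(4|\nabla\zeta|_\omega^2+2\zeta^2)\,\omega^n\le C|B|.$$
We have $|\nabla U|_\theta^2\le|\nabla U|_\omega^2\operatorname{tr}_\theta\omega$. So Cauchy–Schwarz and Lemma 2.1 give $\langle|\nabla U|_\theta\rangle_B\le C$. Since $U_+$ vanishes on a definite fraction of $B$, the Poincaré inequality gives $\langle U_+\rangle_B\le C$, independently of $l$.

Thus $v=2U/l-1$ satisfies $v\le1$, $\Delta_\omega v\ge-\delta$ and $|\{v\ge0\}\cap B|\le C|B|/l$. For large $l$, Lemma 3.1 applies at every point of $B(x,r)$. It gives $u\ge s^{3/4}-s$ there. ∎

**Lemma 3.3 (shrinking).** *There is an integer $R_3=R_3(n,K)$ such that for every $m\in\mathbb N$ there are $J,A_1$, depending only on $n,K,m$, with the following property. Let $\vartheta_0,\dots,\vartheta_J$ be models on $M$, with balls $B_j$. If $2^j\omega$ is $K$-close to $\vartheta_j$ on $B_0(x,A_1)$ for each $j$, then*
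$$B_J(x,m)\subset B_0(x,R_3).$$

The essential point is that $R_3$ does not depend on $m$.

*Proof.* Let $\psi_j,\psi_j'$ be the potentials in the definition of closeness. For $i\le j$,
$$\vartheta_i\le K^2\vartheta_j+dd^c(\psi_i'+K\psi_j).$$
So Lemma 2.4 applies with $R_1=R_1(n,2K^2)$. Put $\epsilon=1/(2(n+5)K^2)$. Choose an integer $r\ge\max\{R(\epsilon),2mR_1+1\}$ and put $A_1=100rR_1$. Applying Lemma 2.4(b) twice gives
$$B_j(x,17r)\subset B_0(x,A_1/2),\qquad B_J(x,m)\subset B_j(x,r-1). \tag{3.1}$$

Choose smooth domains $D_j$ with $B_j(x,16r)\subset D_j\subset B_j(x,17r)$; their boundaries may be empty. For continuous $u$ on $\overline B_0(x,A_1/2)$, let $P_ju$ be the continuous function that equals $u$ outside $D_j$ and solves $(1-\Delta_{\vartheta_j})P_ju=u$ in $D_j$. The operator $P_j$ is positive and fixes constants.

For smooth $u$ we have $P_ju-u=G_j\Delta_{\vartheta_j}u$. Here $G_j$ is the Dirichlet inverse of $1-\Delta_{\vartheta_j}$, extended by zero, and $0\le G_j1\le1$. Applying this identity to $u+b\psi_j$ shows, for a form $\alpha\ge0$ and a number $b\ge0$, that
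$$dd^cu\ge\alpha-b\,2^j\omega\quad\Longrightarrow\quad P_ju-u\ge G_j(\operatorname{tr}_{\vartheta_j}\alpha)-(n+2)Kb. \tag{3.2}$$

Define probability measures by $\mu_J=\delta_x$ and $\int u\,d\mu_{j-1}=\int P_ju\,d\mu_j$. Then
$$\int u\,d\mu_j-u(x)=\sum_{i=j+1}^J\int(P_iu-u)\,d\mu_i. \tag{3.3}$$

Let $\eta_j$ be a peak function for $\vartheta_j$ at $x$. The function $u=\eta_j+\epsilon\psi_j'$ satisfies $dd^cu\ge-\epsilon K2^j\omega$. Use (3.2) at each level $i>j$, with $\alpha=0$ and $b=\epsilon K2^{j-i}$. By (3.3),
$$\mu_j(B_j(x,r))\ge\int\eta_j\,d\mu_j\ge1-\big(1+2K+(n+2)K^2\big)\epsilon\ge\tfrac12.$$

Next take $u=\psi_0'$, for which (3.2) holds with $\alpha=\vartheta_0$ and $b=K2^{-j}$. Let $e_j$ be the $\vartheta_j$-average of $\operatorname{tr}_{\vartheta_j}\vartheta_0$ on $B_j(x,2r)$. By (R3), $G_j(\operatorname{tr}_{\vartheta_j}\vartheta_0)\ge c(n,r)e_j$ on $B_j(x,r)$. So (3.3) gives
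$$2K\ge\frac c2\sum_{j=1}^Je_j-(n+2)K^2.$$
Hence, for some $j\in\{1,\dots,J\}$,
$$e_j\le C(n,K,m)/J. \tag{3.4}$$

By the segment inequality there is $z$ such that $d_0(z,\cdot)$ has $\vartheta_j$-average at most $CJ^{-1/2}$ on $B_j(x,r)$. Let $y\in B_j(x,r-1)$. For large $J$, more than half of $B_j(y,1)$ lies in $B_0(z,1)$. By Lemma 2.4(a), at least three quarters of it lies in $B_0(y,R_1)$. Thus $d_0(y,z)<R_1+1$. This applies also to $y=x$, so (3.1) proves the lemma with $R_3=2R_1+2$. ∎

## 4. Sections

We treat the local case, $\omega=dd^c\phi$, and the compact case together. Since $L_\phi=f\Delta_\omega$, we work with $\Delta_\omega$. From now on, volumes and averages refer to $\omega_E$ or $\omega_X$, and $\mathbb B$ denotes a Euclidean ball.

### 4.1. Reductions

In the local case, let $h>0$ be smooth on a closed ball of radius $2D$ containing $\overline\Omega$, and let $q>n$. Solve $\det V_{i\bar j}=\Lambda h^n$ on that ball with zero boundary values [CKNS]. Kołodziej's estimate [K] and (2.1) give
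$$-C\|h\|_{L^q}\le V\le0,\qquad\Delta_\omega V\ge nh\ \text{ in }\Omega. \tag{4.1}$$

**Lemma 4.1.** *Conditions (1.1) and (1.2) imply*
$$|\phi(x)-\phi(y)|\le H'|x-y|^{\beta'}+\gamma\quad\text{on }\overline\Omega, \tag{4.2}$$
*where $\beta'=\beta/(4n)$ and $H'$ depends only on the data.*

*Proof.* Extend $\phi$ by zero. For $0<|\xi|\le1$ put
$$s=|\xi|^{1/4},\qquad e=H(2s)^\beta+\gamma\ge s,\qquad v=\phi(\cdot+\xi)-\phi.$$
Since $v\le|\phi|$, the set $O=\{v>e\}$ lies in $\Omega$, at distance at least $2s$ from $\partial\Omega$. The function $\phi$ is bounded and subharmonic, so the integral of $|\nabla\phi|^2$ over $\{\operatorname{dist}(\cdot,\partial\Omega)\ge s\}$ is at most $Cs^{-2}$. Hence $|\overline O|\le C|\xi|^2s^{-4}=C|\xi|$.

On $O$ we have $\Delta_\omega v\ge-n$. Use (4.1) with $q=2n$ and with $h\ge1_{\overline O}$ close to $1_{\overline O}$ in $L^{2n}$. The maximum principle for $v+V$ gives $v\le e+C|\xi|^{1/2n}$. ∎

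Now mollify $\phi$ and $u$. Replace $\Omega$ by a component of a regular sublevel set of the mollified potential, at a level between $-\sigma/3$ and $-\sigma/4$, and subtract that level. Mollification converges in $C^2_{\rm loc}$, and (a)–(c) allow a right-hand side, so all our estimates pass to the limit. After multiplying $\phi$ by a constant and adjusting the data and $\gamma$ by fixed factors, we may assume the following:

*$\Omega$ is a smooth strictly pseudoconvex domain, $\phi\in C^\infty(\overline\Omega)$ is a defining function, $u\in C^\infty(\overline\Omega)$, $1\le f\le\Lambda$, and (4.2) holds.*

In both cases, for $q>n$ and smooth $g$, there is a smooth $v$ with
$$|v|+|\Delta_\omega v-g|\le C\|g\|_{L^q}. \tag{4.3}$$
Locally, solve $\Delta_\omega v=g$ with zero boundary values and use (4.1). On $X$, solve $\Delta_\omega v=g-\text{const}$ and use the uniform $L^s$ bound for the Green function, valid for $s<n/(n-1)$ [GPS].

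### 4.2. The models

**Local case.** Put $\rho=-\phi$ and $\ell=\log\Lambda$. The metric $-(n+1)dd^c\log\rho$ is complete with bounded geometry [CY]. Its volume form is $\rho^{-n-1}\omega_E^n$ times a smooth positive function on $\overline\Omega$. So, for $0<t\le1$, (E) provides $\phi_t=\phi+tw_t$ with
$$\det\big((\phi_t)_{i\bar j}\big)=e^{w_t},\qquad w_t+(n+1)\log\rho\ \text{ bounded}.$$
This last bound need not be uniform. The metric
$$\theta_t=t^{-1}dd^c\phi_t=\omega/t+dd^cw_t$$
is a model, since
$$\operatorname{Ric}\theta_t=\omega/t-\theta_t. \tag{4.4}$$
Moreover,
$$w_t\ge0,\qquad t\Delta_\omega w_t\ge w_t-\ell,\qquad sw_s\le tw_t\quad(s<t). \tag{4.5}$$
The first inequality follows by evaluating the equation at a minimum of $w_t$. The second is (2.1). For the third, note that $\phi_t-\phi_s\to+\infty$ at $\partial\Omega$, and that $w_t\ge w_s\ge0$ at its minimum.

Call a $\theta_t$-ball $B_t(x,r)$ **regular** if $w_t\le\ell+2$ on it. Wherever this bound holds, $\omega/t$ is $K$-close to $\theta_t$ with $K=e^2\Lambda$.

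**Compact case.** Choose $k\ge1$ with $\pm\operatorname{Ric}\omega_X\le k\omega_X$, and let $t\le1/(2k)$. By (E) there is $w_t$ with
$$\theta_t:=\omega/t-\operatorname{Ric}\omega_X+dd^cw_t>0,\qquad(t\theta_t)^n=e^{w_t}\omega_X^n.$$
Again (4.4) holds, and
$$(t^{-1}-k)\omega+dd^c(w_t+k\varphi)\le\theta_t\le(t^{-1}+k)\omega+dd^c(w_t-k\varphi).$$
By Yau's estimate, $|\varphi|\le C$. Evaluating at a minimum of $w_t+k\varphi$ and at a maximum of $w_t-k\varphi$ gives $|w_t|\le C$. So $\omega/t$ is $K$-close to $\theta_t$ on all of $X$, with $K$ uniform. Here we consider only $t\le1/(2k)$, and we call every ball regular.

A constant is **structural** if it depends only on $n$ and $K$. On regular balls, $t^n\theta_t^n$ is comparable to the background volume form.

### 4.3. Nesting and doubling

**Proposition 4.2.** *There are structural constants $\kappa\in(0,1)$ and $A\in\mathbb N$, with $A\ge R_2+2$, such that the following holds. Put*
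$$t_j=\kappa^j,\qquad S_j(x)=B_{t_j}(x,A),\qquad kS_j(x)=B_{t_j}(x,kA).$$
*If $k\ge1$ and $kS_j(x)$ is regular, then $20kS_{j+1}(x)$ is regular and is contained in $\frac k2S_j(x)$. In the local case, also $w_{t_j}(x)\le\ell+1$.*

*Proof.* Take $J,A_1$ from Lemma 3.3 with $m=101R_3$. Put $\kappa=2^{-J}$ and $t=t_j$.

In the local case we first show that, for a small structural $\epsilon$,
$$w_t\le\ell+2\text{ on }\overline B_t(y,R(\epsilon))\quad\Longrightarrow\quad w_s(y)\le\ell+1\ \text{ for }\kappa t\le s\le t. \tag{4.6}$$
By (4.5), $v=w_s-\ell\le Q:=K/\kappa$ on this ball. Let $\eta$ be a peak function for $\theta_t$ at $y$, and put
$$W=v+Q(\eta+\epsilon w_t).$$
We have $dd^c(\eta+\epsilon w_t)\ge-\epsilon\omega/t$. So at an interior maximum of $W$,
$$v\le s\Delta_\omega v\le nQ\epsilon.$$
On the boundary, $\eta<0$. In either case $\max W\le Q+(n+K)Q\epsilon$. Hence $v(y)\le(n+K+1)Q\epsilon$, which is at most $1$ for small $\epsilon$. This proves (4.6).

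Choose $A\ge2(A_1+R(\epsilon)+1)+4R_3+R_2$, and put $r=kA$. For $y\in B_t(x,r/2)$, Lemma 3.3 applies at $y$ to the form $\omega/t$ and the models $\theta_{2^{-i}t}$. Its hypothesis follows from (4.6) in the local case and is automatic on $X$. Thus
$$B_{\kappa t}(y,101R_3)\subset B_t(y,R_3).$$

Divide a $\theta_{\kappa t}$-geodesic from $x$ of length less than $20r$ into at most $r/(5R_3)+1$ pieces of length at most $100R_3$. By induction along the pieces, it stays within $\theta_t$-distance $r/5+R_3<r/2$ of $x$. This proves the inclusion. The remaining assertions follow from (4.6). ∎

Where closeness holds at both scales $t$ and $\kappa t$, we have $\theta_{\kappa t}\le K'\theta_t+dd^c\psi$ with $|\psi|\le K'=2K^2/\kappa$. Put $k_0=10R_1(n,K')$. If $k_0S_j(y)$ is regular, Proposition 4.2 and Lemma 2.4(b) give $S_j(y)\subset k_0S_{j+1}(y)$. By (R1),
$$|k_0S_j(y)|\le C|S_{j+1}(y)|,\qquad|k_0S_j(y)|\le Ct_j^n, \tag{4.7}$$
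with $C$ structural.

## 5. Localization

In the local case we must still find a first regular scale.

**Theorem 5.1.** *There are $j_1$ and $\gamma>0$, depending only on the data, such that $3S_{j_1}(x)$ is regular for every $x\in\Omega_\sigma$.*

*Proof.* Let $\mathcal G_j$ be the set of $x$ for which $3S_j(x)$ is regular, and put
$$a_j=\sup\{\rho(x):x\notin\mathcal G_j\}\le\Lambda^{1/n}D^2.$$
By Proposition 4.2, $a_j$ is nonincreasing. We will find $j_0$ and $c>0$, depending only on the data, such that
$$j\ge j_0,\quad t_j\ge\gamma,\quad a_j\ge\sigma\quad\Longrightarrow\quad a_{j+1}\le a_j-c/j. \tag{5.1}$$
This suffices: choose $j_1$ with $\sum_{j_0\le j<j_1}c/j>\Lambda^{1/n}D^2$, and then $\gamma\le t_{j_1}$. It follows that $a_{j_1}<\sigma$.

To prove (5.1), write $t=t_j$ and $a=a_j$. We may assume $t\le\sigma/8$.

*Step 1: a logarithmic bound.* Let $\rho(x)\ge\sigma/2$ and $r=(t/H')^{1/\beta'}$. By (4.2), $\overline{\mathbb B}(x,r)\subset\Omega$, and $|\phi-\phi(x)|\le2t$ on this ball. The function
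$$h=-(n+1)\log(r^2-|z-x|^2)$$
satisfies $\det h_{i\bar j}=(n+1)^nr^2e^h$. At a maximum point of $\phi_t-th$ we therefore have $w_t-h\le\log((n+1)^nt^nr^2)$. Comparing that point with $x$ gives
$$w_t(x)\le2+n\log\frac{(n+1)t}{r^2}\le Nj,$$
where $N\ge1$ depends only on the data.

*Step 2: a uniform bound just below the level $a$.* Put $b=2Nj/\sigma$. On $\{\sigma/2\le\rho\le a\}$ consider
$$Z=w_t-\ell-1-b(a-\rho+nt).$$
By Step 1, $Z\le0$ where $\rho=\sigma/2$. By Proposition 4.2, $w_t\le\ell+1$ on the closure of $\{\rho>a\}$. So a positive maximum of $Z$ would be attained at an interior point. There (4.5) would give
$$0\ge t\Delta_\omega Z\ge w_t-\ell-bnt>0.$$
Thus $Z\le0$. For large $j_0$ we have $bnt\le\frac12$, and hence
$$w_t\le\ell+2\quad\text{on }\{\rho\ge a-\tau\},\qquad\tau:=\frac1{2b}=\frac{\sigma}{4Nj}. \tag{5.2}$$

*Step 3: improvement.* Let $\rho(x)\ge a-c_1\tau$, where $c_1\in(0,1)$ is a small structural constant. We claim that $S_j(x)$ is regular.

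If $2S_j(x)$ contains a point $y\in\mathcal G_j$, then $S_j(x)\subset3S_j(y)$ and the claim holds. Otherwise $\rho\le a$ on $2S_j(x)$. On that ball the function
$$U=a+\phi_t=a-\rho+tw_t$$
is nonnegative and solves $\Delta_{\theta_t}U=nt$. By (5.2), $U(x)\le c_1\tau+Kt$. The Harnack inequality (R3) for the complete metric $\theta_t$ gives
$$a-\rho\le U\le C(c_1\tau+t)\le\tau\quad\text{on }S_j(x),$$
provided that $c_1$ is small and $j_0$ is large. Now (5.2) proves the claim.

By Proposition 4.2, $x\in\mathcal G_{j+1}$. Hence $a_{j+1}\le a-c_1\tau$, which is (5.1). ∎

In the compact case we need instead that small sections lie in coordinate charts. Put $h_t=\operatorname{tr}_{\theta_t}\omega_X$. The Chern–Lu inequality and the definition of $\theta_t$ give
$$\Delta_{\theta_t}\log h_t\ge-1-Ch_t,\qquad-\Delta_{\theta_t}(\varphi+tw_t)\ge\tfrac12h_t-nt.$$
The maximum principle yields $h_t\le C$, and hence $\Delta_{\theta_t}h_t\ge-Ch_t$.

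Fix $t$ and $m$, and run the proof of Lemma 3.3 with $\vartheta_j=\theta_{2^{-j}t}$ and arbitrary $J$. Since $\omega_X\le C\vartheta_0$, (3.4) and the mean value inequality give $\operatorname{tr}_{\vartheta_j}\omega_X\le C/J$ on $B_j(x,r)$ for some $j$. By (3.1), $B_{2^{-J}t}(x,m)$ has $\omega_X$-diameter at most $CJ^{-1/2}$.

Combining these results with Proposition 4.2, we obtain a uniform $j_*$ with the following property. For all $x\in\Omega_\sigma$ (respectively $x\in X$) and $j\ge j_*$, the ball $2k_0S_j(x)$ is regular. On $X$ it also lies well inside a chart of a fixed finite atlas.

Call the points of the balls $k_0S_{j_*}(x)$ **admissible**. For admissible $y$ and $j\ge j_*$, the ball $k_0S_j(y)$ is regular, so (4.7) holds.

## 6. Proofs of Theorems A and B

### 6.1. The Harnack inequality

**Theorem 6.1.** *Let $x\in\Omega_\sigma$ (respectively $x\in X$) and $j\ge j_*$. There is a structural constant $C$ such that:*

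(i) *If $u\ge0$ and $\Delta_\omega u=0$ on $4S_j(x)$, then $\sup_{S_j(x)}u\le C\inf_{S_j(x)}u$.*

(ii) *If $\Delta_\omega u\ge0$ on $4S_j(x)$, then $\sup_{S_j(x)}u\le C\langle u_+\rangle_{4S_j(x)}$.*

*Proof.* Shift indices so that $j=0$. After adding an arbitrarily small constant, normalize the infimum in (i), or the average in (ii), to be $1$. For any structural $\delta'>0$ there is a structural $Q\ge2$ with
$$|\{u\ge Q^{i+1}\}\cap S_i(y)|\le\delta'|S_i(y)|\qquad(y\in2S_0(x),\ i\ge0). \tag{6.1}$$
In case (ii), this follows from Chebyshev's inequality and (4.7). In case (i), suppose that (6.1) fails. Apply Lemma 3.2 successively on
$$S_i(y),\ S_{i-1}(y),\ \dots,\ S_0(y),\ 3S_0(x).$$
Each of these sets fills a definite fraction of the next, by (4.7) and (R1). We obtain $1\ge c^{i+2}Q^{i+1}$, which is false for $Q>c^{-2}$.

Fix $\delta'$ so small that (6.1) implies the measure hypothesis of Lemma 3.1. Apply that lemma to a positive multiple of $u-Q^{i+1}$. It shows that if $y\in2S_0(x)$ and $u(y)\ge2Q^{i+1}$, then some $y'\in S_i(y)$ has $u(y')\ge\frac32u(y)$.

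Choose integers $m,k$ with $(3/2)^m\ge Q$ and $20^k\ge2m$. Suppose that $u(y_k)\ge2Q^{k+1}$ for some $y_k\in S_0(x)$. By Proposition 4.2, $2mS_k(y_k)$ is regular and lies in $S_0(y_k)\subset2S_0(x)$.

Making $m$ of the above moves at each scale $i\ge k$ produces points $y_{i+1}\in mS_i(y_i)$ with $u(y_{i+1})\ge2Q^{i+2}$. The process stays in $2S_0(x)$, because Proposition 4.2 gives the following inclusions of regular balls:
$$2mS_{i+1}(y_{i+1})\subset mS_i(y_{i+1})\subset2mS_i(y_i).$$
So $u$ is unbounded on $2S_0(x)$, a contradiction. Thus $u<2Q^{k+1}$ on $S_0(x)$. ∎

### 6.2. The Hölder estimate

Let $y$ be admissible, let $g=\Delta_\omega u$, and fix $q\in(n,p)$. Multiply $g$ by a cutoff that equals $1$ on $2S_j(y)$ and is supported in $3S_j(y)$. By (4.3) and (4.7), there is $v$ with
$$|v|+|\Delta_\omega(u-v)|\le Ct_j^{n/q-n/p}\|g\|_{L^p}\quad\text{on }2S_j(y).$$
Put $\tilde u=u-v$, and take its supremum and infimum over $2S_j(y)$. One of $\sup\tilde u-\tilde u$ and $\tilde u-\inf\tilde u$ is at least half the oscillation on at least half of $S_j(y)$. Apply Lemma 3.2 to that function. Since $2S_{j+1}(y)\subset S_j(y)$, we obtain
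$$\operatorname{osc}_{2S_{j+1}(y)}u\le(1-c)\operatorname{osc}_{2S_j(y)}u+Ct_j^{n/q-n/p}\|g\|_{L^p}, \tag{6.2}$$
with $c$ structural. When $g=0$ we take $v=0$, so $u$ need only be defined on $2S_j(y)$.

Apply this to the real and imaginary parts of the coordinates. It shows that the Euclidean diameter of $2S_j(y)$ is at most $Ct_j^a$, for a small structural $a>0$. The gradient estimate (R3) then gives $\operatorname{tr}_{\theta_{t_j}}\omega_E\le Ct_j^{2a}$ on $S_j(y)$. Since $\theta_{t_j}^n\le Ct_j^{-n}\omega_E^n$ there, we get, with $r_j=ct_j^{n/2-a}$,
$$\theta_{t_j}\le r_j^{-2}\omega_E\text{ on }S_j(y),\qquad\mathbb B(y,r_j)\subset S_j(y)\subset2S_j(y)\subset\mathbb B(y,Ct_j^a). \tag{6.3}$$
The first inclusion follows by measuring Euclidean segments up to their first exit from $S_j(y)$.

Iterating (6.2) and using (6.3) proves Theorem A(a). It also proves the first estimate of Theorem B, since the Green function bound gives $\operatorname{osc}_Xu\le C\|g\|_{L^p}$.

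For Theorem A(b) and (c), first subtract the solution of a linear Dirichlet problem, bounded by (4.1). This reduces (b) to solutions and (c) to subsolutions. Then apply Theorem 6.1 with $j=j_*$. By (6.3), a bounded number of sections centred in $E$ cover $E$. Chaining them proves (b).

### 6.3. Hölder regularity of the potential

On $X$, let $\phi$ be the sum of $\varphi$ and a fixed local potential of $\omega_X$. In both cases, (6.3) gives
$$|\Delta(\phi+t_jw_{t_j})|\le Ct_jr_j^{-2},\qquad|w_{t_j}|\le C\qquad\text{on }\mathbb B(y,r_j).$$
So $\phi$ is within $Ct_j$ of a Euclidean harmonic function on this ball.

Put $s=(n/2-a)^{-1}>2/n$. Decreasing $a$, we may assume $s<2$ and $s\ne1$. For every admissible $y$ and $r\le r_{j_*}$, there is thus a harmonic $h_{y,r}$ with
$$|\phi-h_{y,r}|\le Cr^s\quad\text{on }\mathbb B(y,r).$$
Apply the interior derivative estimates to $h_{y,r}-h_{y,r/2}$ and sum over dyadic radii. This gives a polynomial $P_y$ of degree $\lfloor s\rfloor$ with $|\phi-P_y|\le C|z-y|^s$ near $y$, uniformly in $y$. The $C^s$ estimate follows.

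### 6.4. Higher integrability

Let $F=\operatorname{tr}_{\omega_E}\omega=\frac14\Delta\phi$. We first prove that, for admissible $y$, $j\ge j_*$ and $S=S_j(y)$,
$$\langle F\rangle_S\le C\langle F^{1/2}\rangle_{2S}^2, \tag{6.4}$$
with $C$ structural.

Write $t=t_j$, $\theta=\theta_t$ and $F_t=\operatorname{tr}_{\omega_E}(t\theta)$. The Aubin–Yau inequality, (4.4) and closeness give
$$\Delta_\theta\log F_t\ge-\frac{\operatorname{tr}_{\omega_E}\operatorname{Ric}\theta}{\operatorname{tr}_{\omega_E}\theta}\ge-\operatorname{tr}_\theta(\omega/t)\ge-nK-\Delta_\theta\psi.$$
So the mean value inequality applies to $(F_te^\psi)^{1/4}$. We also have
$$F\le F_t\operatorname{tr}_\theta(\omega/t),\qquad F_t\le F\operatorname{tr}_{\omega/t}\theta.$$
By Lemma 2.1, both traces have bounded average on $2S$. Hence, using Cauchy–Schwarz in the last step,
$$\langle F\rangle_S\le C\sup_SF_t\le C\langle F_t^{1/4}\rangle_{2S}^4\le C\langle F^{1/2}\rangle_{2S}^2.$$
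This proves (6.4). Together with (6.3), it also gives $\langle F\rangle_S\le Ct_j^{-n}$.

We finish with a covering argument as in [DFS]. Fix $x\in\Omega_\sigma$ (or $X$). For $r\le r_*:=r_{j_*}/2$ put
$$m(r,\mu)=\int_{\mathbb B(x,r)\cap\{F>\mu\}}F.$$
Since $\phi$ is bounded and subharmonic, $m(r_*,0)\le C$.

Let $\mu$ be large. For $y\in\mathbb B(x,r)$ with $F(y)>\mu$, take the least $j\ge j_*$ with $\langle F\rangle_{S_j(y)}>\mu$. Then $t_j\le C\mu^{-1/n}$, so $j>j_*$. By minimality, (4.7) and (6.4),
$$\langle F\rangle_{2S_j(y)}\le C\mu,\qquad\langle F^{1/2}\rangle_{2S_j(y)}\ge c\mu^{1/2}.$$
Thus, for a structural $N>1$, the set $\{\mu/N<F\le N\mu\}$ fills a definite fraction of $2S_j(y)$. Consequently
$$\int_{S_{j-1}(y)}F\le\mu|S_{j-1}(y)|\le C_1\int_{2S_j(y)\cap\{\mu/N<F\le N\mu\}}F, \tag{6.5}$$
with $C_1$ structural.

Choose a maximal disjoint family of the sets $2S_j(y)$, proceeding in order of increasing $j$. Each $2S_i(y')$ in the original family meets a chosen $2S_j(y)$ with $j\le i$, say at $z$. Then
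$$y'\in2S_i(z)\subset2S_j(z)\subset4S_j(y)\subset S_{j-1}(y).$$
So the corresponding sets $S_{j-1}(y)$ cover $\mathbb B(x,r)\cap\{F>\mu\}$.

Sum (6.5) and use (6.3). With $r'=r+C\mu^{-a/n}$, provided that $r'\le r_*$, we get
$$m(r,N\mu)\le C_1\big(m(r',\mu/N)-m(r',N\mu)\big).$$
Since $m(r',N\mu)\ge m(r,N\mu)$, this implies
$$m(r,N\mu)\le\frac{C_1}{1+C_1}\,m(r',\mu/N).$$
Iterate along $\mu=N^{2k}\mu_0$. For large $\mu_0$, the total loss of radius is less than $r_*/2$. Therefore $m(r_*/2,\mu)\le C\mu^{-2\varepsilon}$ for a structural $\varepsilon>0$.

So $\Delta\phi$ is bounded in $L^{1+\varepsilon}(\mathbb B(x,r_*/2))$. The Calderón–Zygmund estimate gives the $W^{2,1+\varepsilon}$ bound. This completes the proofs of Theorems A and B. ∎

## 7. The Pogorelov estimate and the role of (1.2)

*Proof of Corollary C.* (i) Concavity of $\log\det$ gives $\phi^{i\bar j}(\Delta\phi)_{i\bar j}\ge\Delta\log f$. Take $\gamma\le\sigma/4$. By (4.2), $\Omega_{\sigma/2}$ is at a definite distance from $\partial\Omega$, so $\int_{\Omega_{\sigma/2}}\Delta\phi\le C$. Again by (4.2), the potential $\phi+\sigma/2$ satisfies (1.2) on $\Omega_{\sigma/2}$ with constants $H',\beta'$. Apply Theorem A(c) on this set to $u=\Delta\phi$.

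(ii) The function $\phi$ is a bounded psh exhaustion, so $\Omega$ is pseudoconvex. Choose a smooth strictly pseudoconvex open set $\Omega'$ with $\overline{\Omega_\sigma}\subset\Omega'\Subset\Omega$. By [CKNS] there are smooth solutions $\phi_k$ on $\Omega'$ whose boundary values converge uniformly to $\phi$ and whose densities $f_k\in[\lambda,\Lambda]$ converge to $f$ in $L^2$. By [K] and the comparison principle, $\phi_k\to\phi$ uniformly.

For large $k$, the function $\phi_k+2\sigma$ therefore satisfies (1.1) and (1.2) on $\{\phi_k<-2\sigma\}$. Theorem A(d) passes to the limit, and $\sigma$ is arbitrary.

If $f$ is smooth, take $f_k=f$. Part (i) bounds $\Delta\phi_k$ locally. The complex Evans–Krylov estimate [W] and Schauder theory then give smoothness. ∎

**Example.** Choose smooth functions $g_k$ on the unit sphere with $\frac34\le g_k\le1$, equal to $\frac34$ where $z_1=0$ and to $1$ where $|z_1|\ge e^{-k}$. Let $\phi_k$ be the smooth solution of $\det(\phi_k)_{i\bar j}=1$ in the unit ball with boundary values $g_k$. By comparison,
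$$|z|^2+\tfrac14\max\{k^{-1}\log|z_1|,-1\}\le\phi_k\le|z|^2.$$
So $\phi_k-\frac34$ satisfies (1.1) on $\{\phi_k<\frac34\}$. This set lies between the balls of radii $\sqrt3/2$ and $1$.

Let $P=(0,\sqrt{2/3},0,\dots,0)$. The three circles theorem on the $z_2$-axis, with radii $\frac23$ and $1$, gives
$$\phi_k(P)\le\tfrac12\big(\tfrac49+\tfrac34\big)<0.6.$$
On the other hand, $\phi_k(P+k^{-1}e_1)\to\frac23$. For large $k$, both points lie in $\{\phi_k-\frac34<-\frac1{20}\}$.

Thus the $\phi_k$ have no common modulus of continuity there, although $L_{\phi_k}\phi_k=n$. Without (1.2), the Hölder estimates in Theorem A(a) and (d) fail, and so does Corollary C(i).

## References

[Be] R. Berman, From Monge–Ampère equations to envelopes and geodesic rays in the zero temperature limit, *Math. Z.* 291 (2019).

[Bl] Z. Błocki, Interior regularity of the complex Monge–Ampère equation in convex domains, *Duke Math. J.* 105 (2000).

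[Bu] P. Buser, A note on the isoperimetric constant, *Ann. Sci. ÉNS* 15 (1982).

[C] L. Caffarelli, Some regularity properties of solutions of Monge–Ampère equation, *Comm. Pure Appl. Math.* 44 (1991).

[CG] L. Caffarelli, C. Gutiérrez, Properties of the solutions of the linearized Monge–Ampère equation, *Amer. J. Math.* 119 (1997).

[CKNS] L. Caffarelli, J. J. Kohn, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations II, *Comm. Pure Appl. Math.* 38 (1985).

[ChC] J. Cheeger, T. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, *Ann. of Math.* 144 (1996).

[CHS] H. Chen, J. Hu, L. Sheng, Pogorelov interior estimates and a Liouville theorem for the complex Monge–Ampère equation, arXiv:2609.18265.

[CL] J. Chu, Y. Liu, Quadratic growth rigidity for the complex Monge–Ampère equation, arXiv:2610.26016.

[CX] J. Cheng, Y. Xu, Interior $W^{2,p}$ estimate for small perturbations to the complex Monge–Ampère equation, *Calc. Var. PDE* 62 (2023).

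[CY] S.-Y. Cheng, S.-T. Yau, On the existence of a complete Kähler metric on noncompact complex manifolds and the regularity of Fefferman's equation, *Comm. Pure Appl. Math.* 33 (1980).

[DFS] G. De Philippis, A. Figalli, O. Savin, A note on interior $W^{2,1+\varepsilon}$ estimates for the Monge–Ampère equation, *Math. Ann.* 357 (2013).

[DH] J. Deng, J. Hu, L. Huang, J. Liu, L. Sheng, X. Zhang, An optimal interior $C^{2,\beta}$ estimate for the complex Monge–Ampère equation, arXiv:2611.41865.

[GPS] B. Guo, D. H. Phong, J. Sturm, Green's functions and complex Monge–Ampère equations, *J. Differential Geom.* 127 (2024).

[GPT] B. Guo, D. H. Phong, F. Tong, On $L^\infty$ estimates for complex Monge–Ampère equations, *Ann. of Math.* 198 (2023).

[H] Hölder estimates for complex Monge–Ampère equations with $L^p$ densities on Kähler manifolds, preprint, arXiv:2612.17031.

[HS] J. Hu, L. Sheng, Interior $C^2$ estimates and a Liouville theorem for the complex Monge–Ampère equation under a quadratic lower bound, arXiv:2610.28375.

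[HZ] L. Huang, X. Zhang, The Dirichlet problem for complex Monge–Ampère equations with Hölder continuous right-hand sides, arXiv:2611.11173.

[K] S. Kołodziej, The complex Monge–Ampère equation, *Acta Math.* 180 (1998).

[LT] G. La Nave, G. Tian, A continuity method to construct canonical metrics, *Math. Ann.* 365 (2016).

[LWZ] H. Li, B. Wang, K. Zheng, Global $C^{2,\alpha}$ estimate for complex Monge–Ampère equations on compact Kähler manifolds, arXiv:2610.14870.

[LY] P. Li, S.-T. Yau, On the parabolic kernel of the Schrödinger operator, *Acta Math.* 156 (1986).

[PRS] S. Pigola, M. Rigoli, A. Setti, Maximum principles on Riemannian manifolds and applications, *Mem. Amer. Math. Soc.* 174 (2005).

[SC] L. Saloff-Coste, Uniformly elliptic operators on Riemannian manifolds, *J. Differential Geom.* 36 (1992).

[Sch] T. Schmidt, $W^{2,1+\varepsilon}$ estimates for the Monge–Ampère equation, *Adv. Math.* 240 (2013).

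[W] Y. Wang, On the $C^{2,\alpha}$ regularity of the complex Monge–Ampère equations, *Math. Res. Lett.* 19 (2012).

[WZ] J. Wang, B. Zhou, Sobolev inequalities and regularity of the linearized complex Monge–Ampère and Hessian equations, arXiv:2307.10530.

[X] Y. Xu, Interior Hölder estimate for the linearized complex Monge–Ampère equation, arXiv preprint, January 2023.

[Y] S.-T. Yau, On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation I, *Comm. Pure Appl. Math.* 31 (1978).
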